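\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\numberwithin{equation}{section}

\title{A criterion for L-space surgeries on satellite knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a satellite knot $P(K)$ admits a positive $L$-space surgery if and only if $K$ and two twists of the pattern knot do, and the two-variable Alexander polynomial of $P$ satisfies certain explicit inequalities. For the $(p,q)$-cable these reduce to $q/p\geq 2g(K)-1$. This answers a question of Hom. We then show that the pattern is a strongly quasipositive braid containing the $(w,(2g(K)-1)w+1)$-torus braid, where $w$ is the winding number, and that for $w\geq2$ there are finitely many such patterns up to twisting exactly when $w$ is prime.
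\end{abstract}

\maketitle

\section{Introduction}

The Heegaard Floer homology of a rational homology sphere $Y$, which we take with $\Z/2$ coefficients, satisfies $\dim\widehat{HF}(Y)\geq |H_1(Y;\Z)|$. Following Ozsv\'ath and Szab\'o \cite{OSlens}, one calls $Y$ an \emph{$L$-space} when equality holds. A knot in $S^3$ is an \emph{$L$-space knot} if some positive surgery on it is an $L$-space. This paper concerns the behavior of that property under satellite operations.

A \emph{pattern} is a knot $P$ in $V=D^2\times S^1$ that does not lie in a ball. We orient it so that its winding number $w$ is non-negative. We write $P(K)$ for the untwisted satellite with companion $K$, and $P_j$ for the pattern obtained from $P$ by $j$ right-handed full twists of $V$. The unknot is denoted by $U$. Throughout, $K$ is a non-trivial knot of genus $g=g(K)$.

Hedden \cite{Hedden} and Hom \cite{HomCable} proved that the $(p,q)$-cable of $K$ is an $L$-space knot if and only if $K$ is an $L$-space knot and $q/p\geq 2g-1$. Criteria of the same kind are known for other special patterns, including Berge--Gabai knots, by Hom, Lidman and Vafaee \cite{HLV}, and patterns coming from two-bridge links, by Santoro and Zhou \cite{SZ}. For general patterns there are necessary conditions. If $P(K)$ is an $L$-space knot, then so are $K$ and $P_j(U)$ for $j\geq 1-2g$, by \cite[Section 3]{HomSat} and the gluing theorem of Hanselman, Rasmussen and Watson \cite{HRW}. Moreover $P$ is a closed braid, by Baker and Motegi \cite{BMot}. Hom gave sufficient conditions in \cite{HomSat}, and asked for conditions that are both necessary and sufficient \cite[Question 1.7]{HomSat}. Our first theorem provides them.

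Let $\Delta_P(t,x)$ be the Alexander polynomial of $V\setminus P$, where $t$ is the class of a meridian of $P$ and $x$ is the class of $\{pt\}\times S^1\subset\partial V$. This is the Alexander polynomial of the link formed by $P(U)$ and a meridian of $V$. If $w\geq1$, the Torres formula lets us normalize it, up to a power of $t$, so that
$$\Delta_P(t,x)=\sum_i f_i(t)\,x^i,\qquad \Delta_P(1,x)=1+x+\dots+x^{w-1}.$$
For $f,h\in\Z[t^{\pm1}]$, write $f\preceq h$ if $(f-h)/(1-t)$ is a Laurent polynomial with non-negative coefficients. Thus $t^a\preceq t^b$ if and only if $a\leq b$.

\begin{Theorem}\label{main}
The satellite $P(K)$ is an $L$-space knot if and only if $w\geq 1$ and
\begin{itemize}
\item[(i)] $K$, $P(U)$ and $P_1(U)$ are $L$-space knots,
\item[(ii)] $f_i\preceq t^wf_i$ for all $i$, and
\item[(iii)] $t^{(2g-1)w}f_{i-1}\preceq f_i$ for $1\leq i\leq w-1$.
\end{itemize}
\end{Theorem}

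For the $(p,q)$-cable we have $w=p$ and $f_i=t^{qi}$ for $0\leq i<p$. So (ii) is automatic and (iii) reads $q/p\geq 2g-1$.

Hom also asked whether the patterns satisfying her conditions are braids, strongly quasipositive braids, or positive braids \cite[Question 1.8]{HomSat}; compare \cite[Question 22]{BMoo}. The first part was settled in \cite{BMot}, and we settle the second in a sharp form. A braid in $B_w$ is \emph{strongly quasipositive} if it is a possibly empty product of the band generators
$$a_{ij}=(\sigma_{j-1}\cdots\sigma_{i+1})\,\sigma_i\,(\sigma_{j-1}\cdots\sigma_{i+1})^{-1},\qquad 1\leq i<j\leq w.$$
Put $\delta=\sigma_{w-1}\cdots\sigma_1$, so that $\delta^q$ closes to the $(w,q)$-cable pattern and $\delta^w$ is the full twist.

\begin{Theorem}\label{braid}
If $P(K)$ is an $L$-space knot, then $P$ is the closure of a $w$-strand braid
$$\delta^{(2g-1)w+1}\beta'$$
with $\beta'$ strongly quasipositive. Consequently
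$$g(P(K))\geq wg+\binom w2(2g-1),$$
with equality if and only if $P$ is the $(w,(2g-1)w+1)$-cable pattern.
\end{Theorem}

The cables show that the exponent is optimal for every $w\geq2$ and every $g$. An earlier constraint relating $g(P(U))$ and $g(K)$ appears in \cite{BMot}. Since $B_w$ has finitely many band generators, Theorem~\ref{braid} shows that only finitely many patterns occur among the satellite $L$-space knots of a given genus. By induction on the genus, the problem of whether there are finitely many $L$-space knots of each genus (see \cite{HW}) therefore reduces to hyperbolic knots.

Call $P$ \emph{admissible} if $P(K)$ is an $L$-space knot for some non-trivial $K$, and call $\{P_j\}_{j\in\Z}$ the \emph{twist family} of $P$.

\begin{Theorem}\label{prime}
Let $w\geq2$. The admissible patterns of winding number $w$ lie in finitely many twist families if and only if $w$ is prime.
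\end{Theorem}

For small winding number or small genus the list is explicit. The non-cable patterns below come from a two-bridge link, and for them the bound $j\geq 2g$ is already in \cite{SZ}.

\begin{Corollary}\label{small}
Suppose that $w\in\{2,3\}$ and that $P$ is not the closure of a power of $\delta$. Then $P(K)$ is an $L$-space knot if and only if $K$ is an $L$-space knot and $P$ is the closure of $\delta^{3j}\sigma_1\sigma_2^{-1}\in B_3$ with $j\geq 2g$. Exactly one satellite $L$-space knot of genus at most $10$ is not a cable of a torus knot, and it has genus $8$.
\end{Corollary}

As in \cite{HomSat}, we cut a large surgery on $P(K)$ along the companion torus. We then apply Rasmussen and Rasmussen's description of $L$-space slopes by Turaev torsion \cite{RR}, which was used for two-bridge links in \cite{SZ}. We do not know whether every admissible pattern is a positive braid, which is the last part of Hom's second question. Remark~\ref{positive} shows that the pattern is positive when $w$ is prime and $g$ is large compared with $w$.

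\section{Proof of Theorem \ref{main}}

The exterior of an $L$-space knot $K$ has $L$-space fillings at the slopes beyond $2g-1$. For $P(K)$ to be an $L$-space knot, a large surgery on $P\subset V$ has to account for all remaining slopes. These form an interval with endpoints $\infty$ and $2g-1$. We will see that it is enough to test the two endpoints, and that the two tests are (ii) and (iii).

Let $E$ be the exterior of $P$ in $V$, and put $m=\partial D^2\times\{pt\}$ and $\ell=\{pt\}\times S^1$. The class $am+b\ell$ has slope $a/b$, and $[-\infty,s]$ denotes the set consisting of $\infty$ and all slopes at most $s$. For a $3$-manifold $Y$ with torus boundary, let $\cL(Y)$ be the set of slopes whose fillings are $L$-spaces, and let $\cL^\circ(Y)$ be its interior. The rational longitude is never in $\cL(Y)$. We say that $Y$ is \emph{Floer simple} if $\cL(Y)$ has more than one element; see \cite[Proposition 1.3]{RR}. We will use the following facts.

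\begin{enumerate}
\item\label{knot} Let $X_K$ be the exterior of $K$. Then $\cL^\circ(X_K)$ is $(2g-1,\infty)$ if $K$ is an $L$-space knot, is $(-\infty,1-2g)$ if the mirror of $K$ is one, and is empty otherwise. All sufficiently large surgeries on an $L$-space knot are $L$-spaces \cite{OSrational}.

\item\label{RR} Let $Y$ be Floer simple, with $H_1(Y)$ infinite cyclic and generated by $T$. Expand the torsion
$$\tau(Y)=\Delta_Y(T)/(1-T),\qquad \Delta_Y(1)=1,$$
in increasing powers of $T$. Every coefficient is $0$ or $1$ \cite[Proposition 1.4]{RR}.

Call a class in $H_1(\partial Y)$, primitive or not, \emph{positive} if it maps to $T^a$ with $a>0$. Call such a class \emph{obstructed} if $(1-T^a)\tau(Y)$ has a negative coefficient, that is, if the support of $\tau(Y)$ is not closed under adding $a$. A slope is \emph{obstructed} if it is the rational longitude or the slope of an obstructed class. In these terms, \cite[Theorem 1.6]{RR} says that $\cL(Y)$ is an interval whose endpoints (which may coincide) are obstructed and whose interior slopes are not.

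If two positive unobstructed classes form a basis of $H_1(\partial Y)$, then every positive class whose slope lies in the cone they span is a non-negative integer combination of them, and so is unobstructed. Hence \emph{if one slope of this closed cone lies in $\cL^\circ(Y)$, then all do}.

\item\label{torsion} Let $Y$ be obtained by gluing a knot exterior $X$, possibly a solid torus, to one boundary component of $E$. Suppose that $w\geq1$, that $H_1(Y)=\langle T\rangle\cong\Z$, and that a generator of $H_1(X)$ maps to $T^w$. By multiplicativity of torsion \cite{Turaev}, up to a power of $T$,
$$\tau(Y)=\Delta_P(t,x)\,\frac{\Delta_X(T^w)}{1-T^w},$$
where $t$ and $x$ are replaced by their images in $H_1(Y)$. Twisting only changes the basis of $H_1(E)$, so that $\Delta_{P_j}(t,x)=\Delta_P(t,t^{jw}x)$.

\item\label{Mr} For $r\in\Z$, let $M_r$ be the result of $r$ surgery on $P\subset V$. The framing is given by the longitude of $P$ that is homologous in $E$ to $w\ell$. Then $[m]=t^w$, and $H_1(M_r)$ is the abelian group generated by $t$ and $x$ with the relation $t^rx^w=1$. For $r>0$ the rational longitude of $M_r$ is $r/w^2$. We have $S^3_r(P(K))=M_r\cup X_K$, with slopes identified by the identity, and
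$$M_r(-j)=S^3_{r+jw^2}(P_j(U))\qquad (j\in\Z).$$

\item\label{glue} If $Y$ and $Y'$ have incompressible torus boundary, then $Y\cup Y'$ is an $L$-space if and only if every slope on the gluing torus lies in $\cL^\circ(Y)\cup\cL^\circ(Y')$ \cite{HRW}. The ``if'' direction clearly also holds when $Y$ is a solid torus.

For all but finitely many $r$, either $M_r$ has incompressible boundary, or $M_r$ is a solid torus and $P$ is a closed braid \cite{Gabai,Scharlemann}. In the second case $S^3_r(P(K))=S^3_{r/w^2}(K)$. Using (\ref{knot}), in both cases and for all sufficiently large $r$,
$$S^3_r(P(K))\text{ is an $L$-space}\iff \cL^\circ(M_r)\cup\cL^\circ(X_K)=\Q\cup\{\infty\}.$$
\end{enumerate}

When $w\geq1$, ``large $r$'' will mean sufficiently large and coprime to $w$. Then $H_1(M_r)=\langle T\rangle\cong\Z$, with $t=T^w$ and $x=T^{-r}$. For an integer $n$, put
$$u=nm+\ell,\qquad v=(nw+1)m+w\ell.$$
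Both $(m,u)$ and $(u,v)$ are bases of $H_1(\partial V)$, and the classes $m$, $-u$, $-v$ are positive in $M_r$ for large $r$. Consider the condition
\begin{equation}\label{star}
t^{nw}f_{i-1}\preceq f_i\qquad\text{for }1\leq i\leq w-1.
\end{equation}
Let $F_i=f_i/(1-t)$, expanded in increasing powers of $t$. For $0\leq i<w$ we have $f_i(1)=1$, so the coefficients of $F_i$ are eventually $1$.

\begin{Lemma}\label{test}
Suppose that $w\geq1$ and that $M_r$ is Floer simple for large $r$. Fix $n\in\Z$. For large $r$, the class $m$ is unobstructed if and only if \textup{(ii)} holds. If \textup{(ii)} holds, then:
\begin{itemize}
\item[(a)] $f_i=0$ unless $0\leq i<w$, and every coefficient of $F_i$ is $0$ or $1$;
\item[(b)] for large $r$, the class $-u$ is unobstructed if and only if \eqref{star} holds;
\item[(c)] for large $r$, the class $-v$ is unobstructed.
\end{itemize}
\end{Lemma}

\begin{proof}
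The core of the surgery torus represents $t$, so $\tau=\tau(M_r)=\Delta_P/(1-t)$ by (\ref{torsion}). Thus $(1-t^w)\tau$ is the image of the Laurent polynomial
$$\sum_i x^i\,\frac{f_i-t^wf_i}{1-t}.$$
For large $r$ its monomials map to distinct powers of $T$. This proves the first assertion.

Assume (ii). If $i\notin[0,w-1]$, then $(1+t+\dots+t^{w-1})f_i$ has non-negative coefficients and vanishes at $t=1$, so $f_i=0$. Hence
$$\tau=\sum_{i=0}^{w-1}x^iF_i(t).$$
The exponents of $T$ in the $i$th summand are congruent to $-ri$ modulo $w$. So distinct summands have disjoint supports, and (a) follows from (\ref{RR}). In particular, for all sufficiently large $N$,
\begin{equation}\label{shift}
F_i-t^NF_{i'}\text{ has non-negative coefficients for all }0\leq i,i'<w.
\end{equation}
The class $-u$ maps to $t^{-nw}x^{-1}$. Since $x^{-1}=t^rx^{w-1}$,
$$(1-t^{-nw}x^{-1})\tau=\sum_{i=1}^{w-1}x^{i-1}\big(F_{i-1}-t^{-nw}F_i\big)+x^{w-1}\big(F_{w-1}-t^{r-nw}F_0\big).$$
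Again the summands have disjoint supports. The last is non-negative by \eqref{shift}, and the others are all non-negative exactly when \eqref{star} holds. This proves (b). Finally, $-v$ maps to $t^{r-(nw+1)w}$, so (c) follows from \eqref{shift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $n=2g-1$, so that \eqref{star} is (iii).

Suppose that $P(K)$ is an $L$-space knot. For $r$ sufficiently large, (\ref{glue}) forces the rational longitude $r/w^2$ of $M_r$ to lie in $\cL^\circ(X_K)$. By (\ref{knot}), $w\neq0$ and $K$ is an $L$-space knot. Applying (\ref{glue}) again gives
\begin{equation}\label{interval}
[-\infty,n]\subset\cL^\circ(M_r).
\end{equation}
The slopes $0$ and $-1$ now give the rest of (i), by (\ref{Mr}). Also $M_r$ is Floer simple, and for large $r$ the classes $m$ and $-u$ are unobstructed by (\ref{RR}). Lemma~\ref{test} gives (ii) and (iii).

Conversely, suppose that $w\geq1$ and that (i)--(iii) hold, and let $r$ be large. By (i) and (\ref{Mr}), the slopes $0$ and $-1$ lie in $\cL(M_r)$, so $M_r$ is Floer simple. The interval $\cL(M_r)$ omits $r/w^2>0$, and so it contains $[-1,0]$. By Lemma~\ref{test}, the classes $m$ and $-u$ are unobstructed. They form a basis, and the slopes of their cone are $[-\infty,n]$, which includes $-1/2\in\cL^\circ(M_r)$. Thus \eqref{interval} holds by (\ref{RR}). Since $\cL^\circ(X_K)=(n,\infty)$, the manifold $S^3_r(P(K))$ is an $L$-space by (\ref{glue}).
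\end{proof}

The same argument gives slightly more, which we need later.

\begin{Lemma}\label{more}
Let $P$ be admissible, and let $n$ be any integer satisfying \eqref{star}. Then $[-\infty,n+1/w]\subset\cL^\circ(M_r)$ for large $r$. Moreover $P_j(U)$ is an $L$-space knot for all $j\geq-n$, and so is $P_{1-n}(T_{2,3})$.
\end{Lemma}

\begin{proof}
By the preceding proof, (ii) holds and $\infty\in\cL^\circ(M_r)$. By Lemma~\ref{test}, the classes $m$, $-u$ and $-v$ are unobstructed. The first assertion follows by applying (\ref{RR}) to the basis $(m,-u)$ and then to $(-u,-v)$. The assertion about $P_j(U)$ follows from (\ref{Mr}). The coefficients of $\Delta_{P_{1-n}}$ are $t^{i(1-n)w}f_i$, and they satisfy (ii) and (iii) with $g=1$. So Theorem~\ref{main} applies to $P_{1-n}(T_{2,3})$.
\end{proof}

\section{Proof of Theorem \ref{braid}}

The Alexander polynomial of a Floer simple manifold determines its Thurston norm. We use this to find a surface in $E$ of small complexity. In a cyclic cover, such a surface can only be made of disks and positive bands, and the lattice structure of the braid group carries this positivity back to $P$.

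We write $\|\cdot\|$ for the Thurston norm and $e(\beta)$ for the exponent sum of a braid. We need four more facts.

\begin{enumerate}
\setcounter{enumi}{5}
\item\label{burau} An admissible pattern is the closure of a braid $\beta\in B_w$ \cite{BMot}, in view of the gluing theorem in (\ref{glue}). For such a pattern, $\Delta_P=\det(I-x\psi(\beta))$, where $\psi$ is the reduced Burau representation \cite{Morton}. We use this normalization from now on. Thus $f_0=1$ and $f_{w-1}=t^{e(\beta)}$, and the symmetry of the Alexander polynomial reads $f_{w-1-i}(t)=t^{e(\beta)}f_i(t^{-1})$.

\item\label{norm} If $Y$ is Floer simple, has incompressible boundary, and $H_1(Y)\cong\Z$, then a generator of $H^1(Y)$ has Thurston norm $\deg\Delta_Y-1$ \cite[Corollary 2.3]{RR}. Here the degree is the difference between the highest and lowest exponents. The Thurston norm is additive when an irreducible manifold is cut along an incompressible torus \cite[Section 3]{EN}.

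\item\label{RT} Let $\Sigma$ be an oriented essential surface without closed components in a surface bundle over the circle, with $\partial\Sigma$ transverse to the fibers. Then $\Sigma$ can be isotoped, keeping $\partial\Sigma$ transverse, so that its only tangencies with the fibers are finitely many saddles. This is the Roussarie--Thurston general position theorem \cite[Theorem 4]{Thurston}.

\item\label{garside} For $y,z\in B_w$, write $y\leq z$ if $y^{-1}z$ is strongly quasipositive. This is a partial order in which any two elements have a greatest lower bound $y\wedge z$. It is preserved by all left multiplications and by right multiplication by $\delta^{\pm1}$. This is the dual Garside structure of Birman, Ko and Lee \cite{BKL}; see \cite{Garside}.
\end{enumerate}

Assume that $P(K)$ is an $L$-space knot, and let $\beta$ be as in (\ref{burau}). If $w=1$, then $P$ is the core of $V$ and there is nothing to prove, so let $w\geq2$. Put
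$$n=2g-1,\qquad q=nw+1,\qquad e=e(\beta).$$
For $0\leq i<w$, let $d_i$ be the lowest exponent in $f_i$. By Lemma~\ref{test}(a), the coefficient of $t^{d_i}$ in $f_i$ is $1$.

\begin{Lemma}\label{strict}
For $1\leq i<w$ we have $d_i\geq d_{i-1}+q$.
\end{Lemma}

\begin{proof}
By (iii), the series $t^{nw}F_{i-1}-F_i$ is non-negative, so $d_i\geq d_{i-1}+nw$. We must rule out equality.

Let $k>w$ be coprime to $w$, and let $Y$ be obtained from $E$ by filling $\partial V$ along the slope $n-1/k$. By \eqref{interval}, the $r$-filling of $Y$ is an $L$-space for large $r$, so $Y$ is Floer simple. The core of the filling torus represents $y=t^{nw}x$, and $H_1(Y)=\langle T\rangle\cong\Z$ with $t=T^k$ and $y=T^w$. By (\ref{torsion}),
$$(1-T^w)\tau(Y)=\sum_{j=0}^{w-1}t^{-jnw}f_j(t)\,y^j,$$
and distinct monomials on the right map to distinct powers of $T$. If $d_i=d_{i-1}+nw$, the lowest terms of the summands $j=i-1$ and $j=i$ give the coefficient $1$ at two exponents $c$ and $c+w$. The coefficients of $\tau(Y)$ are $0$ or $1$. So the first of these says that $c$ is in the support of $\tau(Y)$, and the second says that it is not.
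\end{proof}

\begin{Lemma}\label{bound}
Define $\phi\in H^1(E)$ by $\phi(t)=1$ and $\phi(x)=-q$. Then $\|\phi\|\leq e-q(w-1)$.
\end{Lemma}

\begin{proof}
For a real class $\phi'$, let $\|\phi'\|_A$ be the difference between its largest and smallest values on the monomials of $\Delta_P$. By Lemma~\ref{strict}, the smallest value of $\phi$ is $0$. By the symmetry in (\ref{burau}), the largest is $e-q(w-1)$. So it suffices to prove $\|\phi\|\leq\|\phi\|_A$.

Let $X$ be the exterior of the right-handed trefoil, with meridian $\mu_X$ and longitude $\lambda_X$. For $k\geq1$, form $W_k=E\cup X$ by gluing $\partial X$ to $\partial V$ so that
$$-\mu_X=u+(k-1)v,\qquad \lambda_X=u+kv.$$
The slopes outside $\cL^\circ(X)$ are those of the cone spanned by $-\mu_X$ and $\mu_X+\lambda_X=v$. On $\partial V$ they lie in $[n,n+1/w]$. By Lemma~\ref{more} and (\ref{glue}), $M_r\cup X$ is an $L$-space for large $r$. Hence $W_k$ is Floer simple.

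The group $H_1(W_k)$ is the quotient of $H_1(E)$ by $u+kv=(n+kq)m+(1+kw)\ell$. Since $1+kw$ is coprime to both $w$ and $n+kq$, this group is infinite cyclic. A generator of $H^1(W_k)$ restricts on $E$ to the class $\phi_k$ with
$$\phi_k(t)=1+kw,\qquad\phi_k(x)=-w(n+kq),$$
and its value on $\mu_X$ is $\phi_k(v)=w$. Both $E$ and $X$ are irreducible with incompressible boundary, so this generator has norm $\|\phi_k\|+w$. On the other hand, (\ref{torsion}) gives
$$\frac{\Delta_{W_k}(T)}{1-T}=\Delta_P\big(T^{\phi_k(t)},T^{\phi_k(x)}\big)\,\frac{1-T^w+T^{2w}}{1-T^w},$$
so $\deg\Delta_{W_k}-1\leq\|\phi_k\|_A+w$. By (\ref{norm}), $\|\phi_k\|\leq\|\phi_k\|_A$. Both sides are homogeneous and continuous, and $\phi_k/(kw)\to\phi$.
\end{proof}

The next lemma is the braid foliation argument of Bennequin \cite{Bennequin} and Birman and Menasco \cite{BirMen}; see \cite{IK} for a related application to strong quasipositivity. For $\gamma\in B_w$, let $E_\gamma$ be the exterior in $V$ of its closure, which may be a link. Let $\phi_\gamma\in H^1(E_\gamma)$ take the value $1$ on every meridian of the closure and $0$ on $\ell$.

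\begin{Lemma}\label{bands}
If $\|\phi_\gamma\|\leq e(\gamma)$, then $\gamma$ is conjugate to a strongly quasipositive braid.
\end{Lemma}

\begin{proof}
Choose an incompressible norm-minimizing surface $\Sigma$ dual to $\phi_\gamma$, with no closed components and with coherently oriented boundary on each boundary torus. Its boundary consists of $w$ copies of $\ell$ and one longitude of each component of the closed braid. It has no disk components, so $-\chi(\Sigma)=\|\phi_\gamma\|$.

The manifold $E_\gamma$ is fibered by disks with $w$ holes. Put $\Sigma$ in the position of (\ref{RT}), with the saddles in distinct fibers. By the Poincar\'e--Hopf theorem there are $-\chi(\Sigma)$ saddles. In any other fiber, the arcs of intersection with $\Sigma$ have one endpoint on each hole and $w$ endpoints on the outer boundary. The endpoints on the holes all have the same sign, so each arc joins a hole to the outer boundary. The complement of the arcs in the fiber is therefore a disk. A circle of intersection would be null-homotopic, and so would bound a disk in $\Sigma$. That disk would contain a center tangency, so there are no circles. It follows that each saddle joins two distinct arcs.

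Now embed $V$ in $S^3$ in the standard way and cap off the copies of $\ell$ by disks transverse to the braid axis. The resulting surface meets the axis in $w$ points, and each of its regular leaves runs from the axis to the closed braid. Such a surface is a Bennequin surface: it consists of $w$ disks and one half-twisted band for each saddle. Indeed, a saddle joining the $i$th and $j$th arcs is a band move along a path in the complementary disk, and it changes the arc system by the half twist $a_{ij}^{\pm1}$. Thus $\gamma$ is conjugate to a word of length $\|\phi_\gamma\|$ in the letters $a_{ij}^{\pm1}$. The length of this word is at most its exponent sum, so every letter is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{braid}]
The $w$-fold cover of $V$ restricts to a cover $E_{\beta^w}\to E$. The pullback of $\phi$ takes the value $1$ on the meridians of the closed braid and $0$ on the class $qm+\ell$ of the covering torus. Put $\gamma=\beta^w\delta^{-qw}$. Undoing $q$ full twists identifies $E_{\beta^w}$ with $E_\gamma$, and identifies the pullback with $\phi_\gamma$. Lifting a norm-minimizing surface and using Lemma~\ref{bound}, we get
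$$\|\phi_\gamma\|\leq w\|\phi\|\leq we-qw(w-1)=e(\gamma).$$
Since $\delta^w$ is central, Lemma~\ref{bands} allows us to conjugate $\beta$ so that $\gamma\geq1$.

The passage from $\beta^w$ to $\beta$ is a case of a theorem of Lee \cite{Lee}; here is a short argument. By (\ref{garside}), the map $\Phi(z)=\beta z\delta^{-q}$ is an automorphism of the lattice $B_w$, and $\Phi^w(1)=\gamma\geq 1$. Put
$$y=1\wedge\Phi(1)\wedge\dots\wedge\Phi^{w-1}(1).$$
Then $\Phi(y)=\Phi(1)\wedge\dots\wedge\Phi^w(1)\geq y$. Hence $\beta'=y^{-1}\beta y\delta^{-q}$ is strongly quasipositive, and $\beta$ is conjugate to $\delta^q\beta'$.

The genus of an $L$-space knot is half the degree of its Alexander polynomial. As $\Delta_{P(K)}(t)=\Delta_{P(U)}(t)\Delta_K(t^w)$, it follows that $g(P(K))=wg+g(P(U))$. The Bennequin inequality \cite{Bennequin} is sharp for strongly quasipositive braids, so
$$2g(P(U))=e-w+1=(2g-1)w(w-1)+e(\beta').$$
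Finally $e(\beta')\geq0$, with equality only for $\beta'=1$.
\end{proof}

\section{Proof of Theorem \ref{prime} and Corollary \ref{small}}

By Theorem~\ref{braid}, finiteness will follow if each twist family in question contains an admissible pattern of bounded exponent sum. We first bound the spread of each $f_i$. We then bound the positions of the $f_i$ relative to one another, and it is only here that $w$ must be prime. Two further facts are needed.

\begin{enumerate}
\setcounter{enumi}{9}
\item\label{squier} If $|t|=1$ and $t$ lies in a neighborhood of $1$ depending only on $w$, then $\psi$ preserves a definite Hermitian form \cite{Squier}. For such $t$ and every $\beta\in B_w$, all roots of $\det(I-x\psi(\beta))$ lie on the unit circle.

\item\label{boyd} A Laurent polynomial in $\Z[z^{\pm1},x^{\pm1}]$ of Mahler measure $1$ is, up to a unit, a product of cyclotomic polynomials evaluated at non-constant monomials $z^ax^b$ \cite{Boyd}.
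\end{enumerate}

For an admissible pattern with $w\geq2$, we continue to write $d_i$ for the lowest exponent in $f_i$.

\begin{Lemma}\label{width}
Let $P$ be admissible and $0\leq i<w$. Then the coefficients of $f_i$ lie in $\{0,\pm1\}$, and its exponents lie in $[d_i,d_i+w^2)$.
\end{Lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{test}(a). By (ii), the support of $F_i$ is closed under adding $w$. It is bounded below and contains all large integers, so
$$F_i=\sum_{c\in\Z/w}\frac{t^{b_c}}{1-t^w}$$
for integers $b_c\equiv c \pmod w$, the least of which is $d_i$. The terms of $f_i=(1-t)F_i$ with exponent congruent to $c$ add up to $(t^{b_c}-t^{b_{c-1}+1})/(1-t^w)$. Their coefficients therefore sum to
$$\epsilon_c=(b_{c-1}+1-b_c)/w.$$

For large $j$, the knot $P_j(U)$ is an $L$-space knot by Lemma~\ref{more}. Its exterior has torsion $\sum_k t^{kjw}f_k/(1-t^w)$, and the coefficients of this series are $0$ or $1$. Each of them is a partial sum, along a residue class modulo $w$, of the coefficients of the numerator. For large $j$ the blocks $t^{kjw}f_k$ are far apart, so $\epsilon_c$ is the difference of the partial sums just after and just before the $i$th block. Hence $|\epsilon_c|\leq1$ and $|b_c-b_{c-1}|\leq w+1$. So every $b_c$ is at most $d_i+w^2-1$, and the same is then true of every exponent of $f_i$.
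\end{proof}

\begin{Lemma}\label{linear}
For each prime $w$ there is an integer $C$ such that $|d_i-id_1|\leq C$ for all $0\leq i<w$ and all admissible patterns of winding number $w$.
\end{Lemma}

\begin{proof}
Put $c_i=d_i-id_1$ and $A=\max_i|c_i|$, and note that $c_0=c_1=0$. Suppose that $A\to\infty$ along a sequence of admissible patterns. After passing to a subsequence, $c_i/A\to\alpha_i$, where $\alpha_0=\alpha_1=0$ and some $\alpha_i$ is non-zero.

Fix a real number $\theta$, and substitute $t=\exp(\sqrt{-1}\,\theta/A)$ in
$$\Delta_P(t,t^{-d_1}x)=\sum_{i=0}^{w-1}t^{c_i}\big(t^{-d_i}f_i(t)\big)x^i.$$
By Lemma~\ref{width}, the polynomials $t^{-d_i}f_i$ range over a finite set, and each takes the value $1$ at $t=1$. So the displayed polynomials in $x$ converge to $\sum_i\exp(\sqrt{-1}\,\theta\alpha_i)x^i$. By (\ref{squier}), all roots of the limit lie on the unit circle.

Let $Z\subset(S^1)^w$ be the closed set of points $(z_0,\dots,z_{w-1})$ for which all roots of $\sum z_ix^i$ lie on the unit circle. We have shown that $Z$ contains a non-trivial one-parameter subgroup on which $z_0=z_1=1$. The closure of this subgroup is a torus of positive dimension, and so contains a circle subgroup. Hence there are integers $k_i$, not all zero, with $k_0=k_1=0$, such that all roots in $x$ of
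$$p(z,x)=\sum_{i=0}^{w-1}z^{k_i}x^i$$
lie on the unit circle whenever $|z|=1$. By Jensen's formula, $p$ has Mahler measure $1$, so it factors as in (\ref{boyd}).

No factor has $b=0$, since such a factor would divide the coefficient $1$ of $x^0$. So every factor remains a non-unit of $\Q[x^{\pm1}]$ at $z=1$. But $p(1,x)=1+x+\dots+x^{w-1}$ is irreducible because $w$ is prime. There is thus only one factor, and the exponents $(k_i,i)$ are collinear. As $k_0=k_1=0$, all $k_i$ vanish, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
Let $w$ be prime and put $D=2C+w^2+w$. Given an admissible $P$, choose $j$ with $D\leq d_1+jw<D+w$. The pattern $P_j$ has coefficients $f_i'=t^{ijw}f_i$, with lowest exponents $d_i'=d_i+ijw$. By Lemma~\ref{linear},
$$d_i'-d_{i-1}'\geq D-2C=w^2+w.$$
By Lemma~\ref{width}, all coefficients of $t^wf'_{i-1}/(1-t)$ in degrees at least $d_i'$ equal $1$. With Lemma~\ref{test}(a), this gives $t^wf_{i-1}'\preceq f_i'$. So $P$ satisfies \eqref{star} with $n=1-j$, and $P_j$ is admissible by Lemma~\ref{more}. By Theorem~\ref{braid} and (\ref{burau}), $P_j$ is the closure of a product of
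$$d'_{w-1}\leq(w-1)(D+w)+C$$
band generators. There are finitely many such products.

Now let $w=ab$ with $a,b\geq2$. For $c$ coprime to $b$, let $P^c$ be the $(b,c)$-cable of the $(a,a+1)$-cable pattern. Then $P^c(T_{2,3})$ is an $L$-space knot for large $c$, by \cite{Hedden}. The JSJ piece of the exterior of $P^c$ that meets $\partial V$ is a cable space whose fibers have slope $(a+1)/a$ there, and any non-trivial twist changes this slope. So if $P^c$ and $P^{c'}$ lie in one twist family, they are isotopic. For large $c$ and $c'$, comparing the genera of their satellites then gives $c=c'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{small}]
Every $2$-braid is a power of $\delta$. So by (\ref{burau}) we may assume that $P$ is the closure of some $\beta\in B_3$, in which case $f_1=-\operatorname{tr}\psi(\beta)$. If (ii) holds, then $(1+t+t^2)f_1$ has non-negative coefficients with sum $3$. Evaluating at $t=-1$ gives $f_1(-1)\in\{\pm1,\pm3\}$.

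At $t=-1$ the representation $\psi$ induces an isomorphism $B_3/\langle\delta^3\rangle\cong PSL_2(\Z)$. The elements of trace $\pm1$ are the conjugates of $\delta^{\pm1}$, and those of trace $\pm3$ are the conjugates of $\sigma_1\sigma_2^{-1}$. It remains to consider $\beta=\delta^{3j}\sigma_1\sigma_2^{-1}=\sigma_1^2\delta^{3j-1}$, for which
$$f_0=1,\qquad f_1=t^{3j-1}(1-t+t^2),\qquad f_2=t^{6j}.$$
Here (ii) holds, and (iii) is equivalent to $j\geq2g$. For these $j$, the knots $P(U)$ and $P_1(U)$ are twisted torus knots that Vafaee showed to be $L$-space knots \cite{Vafaee}. Theorem~\ref{main} gives the first assertion.

Now let $P(K)$ be an $L$-space knot of genus at most $10$, with $P$ not the core of $V$. By Theorem~\ref{braid}, $(w,g)$ is one of $(2,1)$, $(2,2)$, $(3,1)$, $(4,1)$, and in the last case $P$ is a cable pattern. The companion is $T_{2,3}$ or $T_{2,5}$, since these are the only $L$-space knots of genus $1$ and $2$ \cite{Ghiggini,FRW}. The only candidates other than cables are thus the satellites of $T_{2,3}$ by $\delta^{3j}\sigma_1\sigma_2^{-1}$ with $j\geq2$. These have genus $3j+2$, so $j=2$. This knot is not a cable, because the braid is pseudo-Anosov and so $E$ is hyperbolic.
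\end{proof}

\begin{Remark}
Condition (ii) cannot be omitted from Theorem~\ref{main}, even for positive braids with many full twists. Let $P$ be the closure of $\sigma_1^4\delta^{3j-1}\in B_3$, with $j\geq1$. Then $P(U)$ and $P_1(U)$ are $L$-space knots \cite{Vafaee}, and
$$f_1=t^{3j-1}(1-t+t^2-t^3+t^4),\qquad f_2=t^{6j+2}.$$
So (iii) holds for large $j$. But $(1+t+t^2)f_1$ has a negative coefficient, and hence $P$ is never admissible.
\end{Remark}

\begin{Remark}\label{positive}
Fix a prime $w$. By Theorem~\ref{prime}, every admissible pattern is the closure of $\delta^{jw}\beta_s$, for $\beta_s$ in a finite list. If $P(K)$ is an $L$-space knot and $g$ is large compared with $w$, then the exponent sum given by Theorem~\ref{braid} forces $j$ to be large. In that case $\delta^{jw}\beta_s$ is a positive braid.
\end{Remark}

\end{document}
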